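\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Ter}{\operatorname{Ter}}
\newcommand{\ewt}{\operatorname{ewt}}

\begin{document}

\title{The number of moduli of singular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimension of the moduli space of reduced curve singularities with given normalization and $\delta$-invariant, namely of Ishii's territory, for any number of branches and in any characteristic. This gives the number of moduli of reduced curves with given arithmetic genus and number of components. In particular the stack of integral curves of arithmetic genus $g$ has dimension $3g-3$ for $g\le15$ and $\lfloor g^2/8\rfloor+g-2$ for $g\ge16$, and we find its components of maximal dimension. The main step is an inequality for numerical semigroups which implies Pflueger's conjecture on the effective weight.
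\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of any characteristic. By a curve we mean a proper, connected, reduced curve over $k$, and its genus is the arithmetic genus. Smooth curves of genus $g$ depend on $3g-3$ parameters. It has been known for fifty years that singular curves can depend on more. Mumford \cite{Mum75} exhibited families of integral curves whose dimension grows quadratically with $g$, and concluded that such curves need not be smoothable. Pinkham \cite{Pin74} found non-smoothable singularities among unions of general lines through a point; see \cite{Ste96} for further examples. Ishii \cite{Ish80} then constructed projective parameter spaces for the singularities with a given normalization. More recently van der Wyck \cite{vdW10} and Bozlee, Guevara and Smyth \cite{BGS23} used such spaces to describe the strata of the stack of all reduced curves. The constructions of Mumford and Pinkham bound the dimensions of these spaces from below. Our purpose is to compute the dimensions.

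We first recall the local parameter spaces. Let $\cO_n=k[[t_1]]\times\dots\times k[[t_n]]$, with Jacobson radical $J$. For $\delta\ge n-1$ the {\bf territory} is
\[
\Ter(\delta,n):=\{R\subset k+J\text{ a $k$-subalgebra}\;|\;\dim_k\cO_n/R=\delta\}.
\]
It is a projective algebraic set (see \S\ref{sec:ter}). Its points are the curve singularities with $n$ branches and $\delta$-invariant $\delta$, together with an identification of the normalization with $\cO_n$. Put
\begin{equation}\label{eq:D}
D(\delta,n):=\max\{c(\delta+1-2c)\;|\;c\in\Z,\ 0\le c\le\delta+1-n\}.
\end{equation}
Mumford's construction produces a Grassmannian of this dimension in $\Ter(\delta,n)$. We show that there is no larger family.

\begin{theorem}\label{thm:ter} For all $n\ge1$ and $\delta\ge n-1$ we have
\[
\dim\Ter(\delta,n)=D(\delta,n)=\begin{cases}(\delta+1-n)(2n-\delta-1)&\text{if }4n\ge3(\delta+1),\\ \lfloor(\delta+1)^2/8\rfloor&\text{otherwise.}\end{cases}
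\]
\end{theorem}

Curves of genus $g$ form an algebraic stack $\cU_g$, locally of finite type over $k$ and with diagonal of finite type; see \cite[App. B]{Smy13}. Denote by $\cU_{g,s}$ the locus of curves with exactly $s$ irreducible components. Thus $\cU_{g,1}$ is the open substack of integral curves.

\begin{theorem}\label{thm:curves} For all $g\ge0$ and $s\ge1$ we have
\[
\dim\cU_{g,s}=3g-3+\max\Big(\{1-s\}\cup\{(c-2)(g+s-1)-2c^2+1\;|\;2\le c\le g\}\Big).
\]
In particular
\[
\dim\cU_{g,1}=\begin{cases}3g-3&\text{if }g\le15,\\ \lfloor g^2/8\rfloor+g-2&\text{if }g\ge16.\end{cases}
\]
For $g\le15$ the only component of $\cU_{g,1}$ of maximal dimension is the closure of the locus of smooth curves. For $g\ge16$ there is exactly one component of maximal dimension for each integer $c$ with $|4c-g|\le2$. Its general member is a rational curve with a single singular point, at which it is formally isomorphic to $g+1-c$ general lines through the origin of $\A^{g+1-2c}$.
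\end{theorem}

Both theorems come from a statement about numerical semigroups, i.e. submonoids $S\subset\Z_{\ge0}$ with finite complement. The elements of the complement are the {\bf gaps} of $S$, their number is the {\bf genus}, and the least positive element of $S$ is the {\bf multiplicity}. A {\bf generator} is a positive element of $S$ which is not the sum of two positive elements of $S$. In his work on Weierstrass points, Pflueger \cite{Pfl18} introduced the {\bf effective weight}
\[
\ewt(S):=\#\{(a,b)\;|\;a\text{ a generator, }b\text{ a gap, }a<b\}.
\]
On the basis of a computer search he conjectured that $\ewt(S)\le\lfloor(g+1)^2/8\rfloor$ when $S$ has genus $g$; see also \cite{Kap17}. We know of no earlier proof of this conjecture. We need, and prove, a finer bound that involves the multiplicity.

\begin{theorem}\label{thm:ewt} Let $S$ be a numerical semigroup of genus $g$ and multiplicity $m$, and let $c=g+1-m$ be the number of gaps larger than $m$. Then
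\[
\ewt(S)\le c\cdot\max(m-c,\;m/2).
\]
Consequently $\ewt(S)\le D(g,m)\le\lfloor(g+1)^2/8\rfloor$.
\end{theorem}

The passage from singularities to semigroups consists of two standard steps. We let the $n$ branches collide, and we note that a unibranch singularity is determined by one normalized power series for each generator of its semigroup (compare \cite{Ham19}). The new input is Theorem \ref{thm:ewt}. It is easy when all gaps are smaller than $2m$, which is the case of Mumford's examples. The difficulty is that a gap far beyond $2m$ can lie above almost $m$ generators. We encode $S$ as a walk on $\Z$, show that such a gap forces the walk to be non-negative $m$ steps earlier, and sum the resulting estimates along residue classes modulo $m$, where they telescope.

The paper is organized as follows. In \S\ref{sec:ter} we set up the territories and recall the lower bound. In \S\ref{sec:red} we reduce the upper bound to semigroups. The proof of Theorem \ref{thm:ewt} occupies \S\ref{sec:ewt}, which can be read on its own. We deduce Theorem \ref{thm:ter} in \S\ref{sec:dim} and Theorem \ref{thm:curves} in \S\ref{sec:curves}. Lastly \S\ref{sec:ex} contains examples, including an application to Hilbert schemes.

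\section{Ishii's territories}\label{sec:ter}

Fix $n\ge1$, $\delta\ge n-1$ and an integer $N\ge\max(3,\delta^2+\delta)$.

\begin{lemma}\label{lem:cond} Every $R\in\Ter(\delta,n)$ contains $J^N$.
\end{lemma}

\begin{proof} The conductor $\{x\in R\;|\;x\cO_n\subset R\}$ is the kernel of $R\to\operatorname{End}_k(\cO_n/R)$. It is an ideal of $\cO_n$ of colength at most $\delta+\delta^2$, and hence contains $J^N$.
\end{proof}

Therefore $\Ter(\delta,n)$ is a closed subset of the Grassmannian of subspaces of codimension $\delta$ in $\cO_n/J^N$. We give it the reduced structure, which does not depend on $N$.

We will repeatedly use the following observation. For an integer $q\ge0$ we have $8c(q-2c)=q^2-(q-4c)^2$. Hence
\begin{equation}\label{eq:max}
\max_{c\in\Z}c(q-2c)=\lfloor q^2/8\rfloor,\quad\text{attained exactly when }|4c-q|\le2,
\end{equation}
and $c(q-2c)$ increases with $c$ for $c\le q/4$. This gives the second equality in Theorem \ref{thm:ter}. The next proposition is the construction of \cite{Mum75}, with several branches allowed.

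\begin{proposition}\label{prop:lower} We have $\dim\Ter(\delta,n)\ge D(\delta,n)$.
\end{proposition}

\begin{proof} Let $c$ attain the maximum in (\ref{eq:D}) and put $m=\delta+1-c\ge n$. As the maximum is non-negative, $c\le m$. Choose an ideal $I\subset J$ of colength $m$ in $\cO_n$. Then $\dim I/I^2=m$. For every subspace $V$ with $I^2\subset V\subset I$ and $\dim I/V=c$, the space $k+V$ is a subalgebra of codimension $m-1+c=\delta$. These subalgebras form a Grassmannian of dimension $c(m-c)=c(\delta+1-2c)$.
\end{proof}

\section{Reduction to one branch}\label{sec:red}

Choose distinct $\alpha_1,\dots,\alpha_n\in k$. For $\lambda\in k$ put
\[
p_\lambda:=\prod_{i=1}^n(t-\lambda\alpha_i),\qquad A_\lambda:=k[t]/(p_\lambda^N).
\]
Since $p_\lambda$ is monic, the algebras $A_\lambda$ form a vector bundle over $\A^1$, and the subspaces $p_\lambda A_\lambda$ and $p_\lambda^2A_\lambda$ form subbundles. Let
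\[
Z:=\{(\lambda,R)\;|\;R\subset k+p_\lambda A_\lambda\text{ a subalgebra, }\dim A_\lambda/R=\delta\}.
\]
This is a closed subset of a Grassmann bundle over $\A^1$, and so it is proper over $\A^1$. We write $Z_\lambda$ for its fibers. We have $A_1\cong\cO_n/J^N$, with $p_1A_1$ corresponding to $J/J^N$. Thus $Z_1=\Ter(\delta,n)$.

\begin{lemma}\label{lem:limit} Let $Y\subset Z_1$ be closed and irreducible. There is a closed irreducible $\cY\subset Z$ with $\cY_1=Y$, such that $\cY_0$ is non-empty and of pure dimension $\dim Y$.
\end{lemma}

\begin{proof} For $\lambda\ne0$ the substitution $t\mapsto t/\lambda$ is an isomorphism $A_1\to A_\lambda$ that sends $p_1$ to $\lambda^{-n}p_\lambda$. It identifies the part of $Z$ over $\mathbb{G}_m$ with $\mathbb{G}_m\times Z_1$. Let $\cY$ be the closure of $\mathbb{G}_m\times Y$. By properness $\cY_0$ is non-empty. It is the zero locus of the non-zero function $\lambda$ on an irreducible variety of dimension $\dim Y+1$.
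\end{proof}

Now let $R\in Z_0$, a subalgebra of $k[t]/(t^{nN})$. The orders of the non-zero elements of its preimage in $k[[t]]$ form a numerical semigroup $S$. It has genus $\delta$ and multiplicity at least $n$, and all its gaps are smaller than $nN$. Let $Z_0^S\subset Z_0$ be the set of $R$ with semigroup $S$. It is the intersection of $Z_0$ with a Schubert cell, and $Z_0$ is a finite union of such sets.

\begin{lemma}\label{lem:cell} We have $\dim Z_0^S\le\ewt(S)$.
\end{lemma}

\begin{proof} Each $R\in Z_0^S$ has a unique basis of the form
\[
f_a=t^a+\sum_{b>a,\;b\notin S}x_{ab}t^b\qquad(a\in S,\ a<nN),
\]
and the $x_{ab}$ are the coordinates on the Schubert cell. Consider the $f_a$ for which $a$ is a generator. Every element of $S$ smaller than $nN$ is the order of a monomial in them, so these monomials span $R$. Hence the morphism $Z_0^S\to\A^{\ewt(S)}$ given by the $x_{ab}$ with $a$ a generator is injective.
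\end{proof}

\section{The effective weight}\label{sec:ewt}

In this section $S$ is a numerical semigroup of genus $g$ and multiplicity $m$, and $S^*=S\setminus\{0\}$. A gap is {\bf large} if it exceeds $m$. There are $c=g+1-m$ large gaps. For a large gap $b$ let $w(b)$ be the number of generators smaller than $b$. Since no generator is smaller than $m$, the effective weight is the sum of $w(b)$ over the large gaps.

A {\bf class} will mean a residue class modulo $m$. As $S+m\subset S$, the gaps in a class are smaller than the elements of $S$ in that class. A class contains at most one generator, which must be its least element in $S^*$.

\subsection{Active gaps}

Define a walk $h:\Z_{\ge0}\to\Z$ by $h(m-1)=0$ and
\[
h(x)-h(x-1)=\begin{cases}1&\text{if }x\notin S,\\-1&\text{if }x\in S\end{cases}\qquad(x\ge1).
\]
Thus $h(x)=x-m+1$ for $0\le x<m$. For $x\ge m$, the value $h(x)$ is the number of gaps in $[m,x]$ minus the number of elements of $S$ in $[m,x]$.

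\begin{definition} A large gap $b$ is {\bf inactive} if $b+m\in S^*+S^*$, and {\bf active} otherwise.
\end{definition}

\begin{lemma}\label{lem:basic} Let $b$ be a large gap.
\begin{enumerate}
\item We have $2w(b)\le m-h(b)+h(b-m)$.
\item If $b$ is active, then $h(b)\ge0$.
\item If $b$ is inactive, then $b$ is the largest gap in its class, and this class contains no generator.
\end{enumerate}
\end{lemma}

\begin{proof} If $a<b$ is a generator, the representative of its class in $(b-m,b]$ is at least $a$, and so lies in $S$. Distinct generators give distinct representatives. The number of elements of $S$ in $(b-m,b]$ is $\frac12(m-h(b)+h(b-m))$, which proves (1).

If $b$ is active, the reflection $x\mapsto b+m-x$ of $[m,b]$ sends elements of $S$ to gaps. This proves (2).

If $b$ is inactive, then $b\notin S$ and $b+m\in S$. So $b+m$ is the least element of $S^*$ in its class, and by assumption it is not a generator. This proves (3).
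\end{proof}

Let $b_1<\dots<b_c$ be the large gaps. Let $v$ be the largest index for which $b_v$ is active, with $v=0$ if there is none. Put $u=c-v$, and let $i$ be the number of inactive gaps among $b_1,\dots,b_v$. Altogether there are $u+i$ inactive gaps. By Lemma \ref{lem:basic}(3) they lie in distinct classes, none of which contains a generator. So $S$ has at most $m-u-i$ generators, and
\begin{equation}\label{eq:split}
\ewt(S)\le\sum_{a=1}^vw(b_a)+u(m-u-i).
\end{equation}

\subsection{Few large gaps}

\begin{proposition}\label{prop:few} If $2c\le m$, then $\ewt(S)\le c(m-c)$. If $2c<m$ and equality holds, then $S$ contains every integer $\ge2m$.
\end{proposition}

\begin{proof} If $v>0$, Lemma \ref{lem:basic}(2) shows that $S$ has at most $v$ elements in $[m,b_v]$. So $w(b_a)\le v$ for $a\le v$. For any $v$ we get from (\ref{eq:split}) that
\[
\ewt(S)\le v^2+u(m-u)=c(m-c)-v(m-2c).
\]
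This proves the inequality. If $2c<m$ and equality holds, then $v=0$. A gap $b>2m$ would make $b-m$ an active gap, so there is none.
\end{proof}

\subsection{Many large gaps}

\begin{proposition}\label{prop:many} If $2c\ge m$, then $\ewt(S)\le mc/2$.
\end{proposition}

\begin{proof} If $v=0$, then (\ref{eq:split}) gives $\ewt(S)\le c(m-c)\le mc/2$. We assume $v\ge1$.

We first bound the walk from below. For $a\le v$, let $a'\ge a$ be the least index with $b_{a'}$ active. From $b_a$ to $b_{a'}$ the walk makes $a'-a$ steps up, so $h(b_a)\ge-(a'-a)$ by Lemma \ref{lem:basic}(2). If $b_a$ is the $j$-th largest of the inactive gaps among $b_1,\dots,b_v$, then $a'-a\le j$. Consequently
\begin{equation}\label{eq:walk}
h(b_a)\ge-i\quad(a\le v),\qquad\sum_{b\in B}h(b)\ge-\binom{i+1}2\quad\text{for every }B\subset\{b_1,\dots,b_v\}.
\end{equation}

Let $b_1,\dots,b_\ell$ be those among $b_1,\dots,b_v$ that are smaller than $2m$. If $b>2m$ is a gap, then $b-m$ is a large gap. Hence $\{b_1,\dots,b_v\}$ is the disjoint union of $\ell$ progressions
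\[
b_a,\ b_a+m,\ \dots,\ b_a^*\qquad(1\le a\le\ell),
\]
which lie in distinct classes. We sum Lemma \ref{lem:basic}(1) along each progression. The sum telescopes, and $h(b_a-m)=b_a-2m+1$ for $a\le\ell$. We obtain
\[
2\sum_{a=1}^vw(b_a)\le mv-\Delta,\qquad\text{where}\quad\Delta:=\sum_{a=1}^{\ell}h(b_a^*)+\sum_{a=1}^{\ell}(2m-1-b_a).
\]
Put $z:=m-2u-2i$. Together with (\ref{eq:split}) this gives $2\ewt(S)\le mc+uz-\Delta$. It remains to prove that
\begin{equation}\label{eq:goal}
\Delta\ge uz.
\end{equation}

For $a\le\ell$ we have the two estimates
\begin{equation}\label{eq:two}
2m-1-b_a\ge\ell-a,\qquad 2m-1-b_a\ge m-2a-i.
\end{equation}
The first holds because $b_a<\dots<b_\ell\le2m-1$. The second follows from (\ref{eq:walk}), since $h(b_a)=2a-(b_a-m+1)$.

By Lemma \ref{lem:basic}(3), the gap $b_v$ and the $i$ inactive gaps below it lie in distinct classes. So $\ell\ge i+1$. The first estimate in (\ref{eq:two}) and (\ref{eq:walk}) give $\Delta\ge\binom\ell2-\binom{i+1}2\ge0$. This proves (\ref{eq:goal}) unless $u\ge1$ and $z\ge1$, which we assume from now on.

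Let $r$ be an integer with $1\le r\le\ell-i$. We use the second estimate in (\ref{eq:two}) for $a\le r$ and the first for $a>r$. As $\ell-r\ge i$, we get
\[
\Delta\ge r(m-r-1-i)+\binom{\ell-r}2-\binom{i+1}2\ge r(m-r-1-i)-i.
\]
Since $i\le ri$ and $m-2i=2u+z$, it follows that
\begin{equation}\label{eq:r}
\Delta\ge r(2u+z-r-1).
\end{equation}
We choose $r$ according to the position of $b_v$, which is not equal to $2m$.

Suppose that $b_v>2m$. Then $b_1,\dots,b_\ell$ are all the gaps in $(m,2m)$, so every large gap lies in one of their $\ell$ classes. The $u+i$ inactive gaps lie in distinct classes, so $u\le\ell-i$. Taking $r=u$ in (\ref{eq:r}) gives $\Delta\ge u(u+z-1)\ge uz$.

Suppose that $b_v<2m$. Then $\ell=v=c-u\ge m/2-u=z/2+i$. So we may take $r=\lceil z/2\rceil$. If $z=2r$, then (\ref{eq:r}) gives $\Delta\ge uz+r(r-1)\ge uz$. If $z=2r-1$, it gives $\Delta\ge uz+u+r(r-2)\ge uz$, because $u\ge1$ and $r(r-2)\ge-1$. This proves (\ref{eq:goal}).
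\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ewt}] The first inequality is the combination of Propositions \ref{prop:few} and \ref{prop:many}. If $2c\le m$, then $c(m-c)=c(g+1-2c)\le D(g,m)$ by definition. If $2c>m$, then
\[
\ewt(S)\le mc/2\le(m+c)^2/8=(g+1)^2/8.
\]
In this case $c\ge\lceil(g+1)/4\rceil$, so $D(g,m)=\lfloor(g+1)^2/8\rfloor$ by (\ref{eq:max}). Finally $D(g,m)\le\lfloor(g+1)^2/8\rfloor$ holds in all cases, again by (\ref{eq:max}).
\end{proof}

\section{The dimension of a territory}\label{sec:dim}

\begin{proof}[Proof of Theorem \ref{thm:ter}] By Lemma \ref{lem:limit} we have $\dim\Ter(\delta,n)\le\dim Z_0$. Let $Z_0^S$ be non-empty, so that $S$ has genus $\delta$ and multiplicity $m\ge n$. Lemma \ref{lem:cell} and Theorem \ref{thm:ewt} give
\[
\dim Z_0^S\le\ewt(S)\le D(\delta,m)\le D(\delta,n).
\]
Hence $\dim\Ter(\delta,n)\le D(\delta,n)$. The opposite inequality is Proposition \ref{prop:lower}.
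\end{proof}

When there are many branches we can also identify the largest component.

\begin{proposition}\label{prop:unique} Put $c=\delta+1-n$, and suppose that $n\ge3$ and $3c\le n+1$. Then the Grassmannian $G:=\{R\in\Ter(\delta,n)\;|\;J^2\subset R\}$ is the only irreducible component of $\Ter(\delta,n)$ of maximal dimension. Its general point is the singularity of $n$ general lines through the origin of $\A^{n-c}$.
\end{proposition}

\begin{proof} The hypotheses imply $2c<n$. They also imply that $c'(\delta+1-2c')$ is strictly increasing for integers $0\le c'\le c$, as the increment from $c'-1$ to $c'$ is $\delta+3-4c'\ge n+2-3c>0$. So $D(\delta,n)=c(n-c)=\dim G$, and $D(\delta,m)<c(n-c)$ for $n<m\le\delta+1$.

Let $G_0\subset Z_0$ be the set of $R$ that contain $t^{2n}A_0$. It is a Grassmannian of dimension $c(n-c)$. Suppose that $\dim Z_0^S=c(n-c)$. By Lemma \ref{lem:cell} and Theorem \ref{thm:ewt}, the multiplicity of $S$ is $n$. By Proposition \ref{prop:few}, $S$ contains every integer $\ge2n$, and so $Z_0^S\subset G_0$. Hence $\dim(Z_0\setminus G_0)<c(n-c)$.

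Let $Y$ be a component of $\Ter(\delta,n)$ of dimension $c(n-c)$, and let $\cY$ be as in Lemma \ref{lem:limit}. By the previous paragraph $\cY_0$ contains $G_0$. In particular it contains the algebra $R_0$ spanned by $1$ and the $t^a$ with $n\le a\le2n-c-1$ or $a\ge2n$.

For $(\lambda,R)\in Z$ put $\fm_R=R\cap p_\lambda A_\lambda$. Multiplication defines a map
\[
\fm_R\otimes\fm_R\longrightarrow p_\lambda^2A_\lambda
\]
of vector bundles on $Z$. At $R_0$ its image contains $t^a$ for $2n\le a\le4n-2c-2$ and for $a\ge3n$. Since $2c<n$, the map is surjective at $R_0$. It is then surjective on a dense open subset of $\cY$, where consequently $R\supset p_\lambda^2A_\lambda$. This is a closed condition, so it holds on all of $\cY$. Therefore $Y=G$.

A point of $G$ has the form $k+V+J^2$ for a subspace $V\subset\bigoplus kt_i$ of dimension $n-c$. For general $V$, the surjectivity just proved shows that $V\cdot V$ spans $\bigoplus kt_i^2$. Moreover $V$ contains an element whose coordinates are all non-zero. So $V$ generates the algebra topologically, which is the last assertion.
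\end{proof}

\section{The stack of reduced curves}\label{sec:curves}

\subsection{Stratification by type}

We use the description of curves by their normalizations, as in \cite{vdW10,BGS23}, and recall the part that we need. Fix $g$ and $s$, and put $\delta=g+s-1$. A {\bf type} $\tau$ consists of
\begin{enumerate}
\item integers $g_1,\dots,g_s\ge0$, the genera of the components of the normalization,
\item pairs $(\delta_i,n_i)$ with $\delta_i\ge1$ and $1\le n_i\le\delta_i+1$, one for each singular point, and
\item an assignment of each of the $\sum n_i$ branches to one of the $s$ components.
\end{enumerate}
We require that the resulting configuration be connected and that $\sum g_j+\sum\delta_i=\delta$, which says that the genus is $g$. There are finitely many types. Connectedness gives $\sum(n_i-1)\ge s-1$, and hence
\begin{equation}\label{eq:conn}
s-1\le\sum\delta_i\le\delta,\qquad\sum(\delta_i+1-n_i)\le g.
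\end{equation}

Let $\cM_\tau$ be the product over $j$ of the stacks of smooth curves of genus $g_j$, with one marked point for each branch assigned to the $j$-th component. It is smooth and irreducible, of dimension $\sum(3g_j-3)+\sum n_i$. Fix $N\ge\max(3,\delta^2+\delta)$. For a family $\pi:\tilde C\to B$ in $\cM_\tau$, let $E_i$ be the sum of the $n_i$ sections that belong to the $i$-th singular point. Let $\cN_\tau$ be the stack of such families together with subalgebras
\[
\cR_i\subset\cO_B+\pi_*\big(\cO(-E_i)/\cO(-NE_i)\big)\subset\pi_*\cO_{NE_i}
\]
such that $\pi_*\cO_{NE_i}/\cR_i$ is locally free of rank $\delta_i$. It is closed in a product of Grassmann bundles over $\cM_\tau$. The reduced fiber over any $k$-point is $\prod_i\Ter(\delta_i,n_i)$. By Theorem \ref{thm:ter},
\begin{equation}\label{eq:dimN}
\dim\cN_\tau=3g-3+\sum_ie_i,\qquad e_i:=n_i+D(\delta_i,n_i)-3\delta_i.
\end{equation}

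\begin{lemma}\label{lem:pinch} There is a representable quasi-finite morphism $\coprod_\tau\cN_\tau\to\cU_g$ with image $\cU_{g,s}$. In particular $\dim\cU_{g,s}=\max_\tau\dim\cN_\tau$.
\end{lemma}

\begin{proof} We pinch $\tilde C$ along the finite morphisms $NE_i\to\operatorname{Spec}\cR_i$, as in \cite{Fer03}. Concretely, locally on $B$ there is an affine open $V\subset\tilde C$ containing all the $E_i$, and we replace $\cO(V)$ by the preimage of $\prod\cR_i$. The quotient of $\cO(V)$ by this subring is locally free over $B$. So the resulting family $C\to B$ is flat, and its formation commutes with base change. Its fibers are curves of type $\tau$, whose normalizations are the fibers of $\tilde C$. This defines the morphism.

By Lemma \ref{lem:cond} every curve in $\cU_{g,s}(k)$ arises in this way. Its lifts are given by orderings of its components, singular points and branches, so there are finitely many. An automorphism of $\tilde C$ over $B$ that induces the identity on $C$ is the identity away from the Cartier divisor $\sum E_i$, and hence everywhere. So the morphism is representable. After pulling back to a smooth chart of $\cU_g$ of finite type, it becomes a quasi-finite morphism of algebraic spaces of finite type. Such a morphism has constructible image, of the same dimension as its source.
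\end{proof}

\subsection{Proof of Theorem \ref{thm:curves}}

Fix a type $\tau$. For each $i$ choose $c_i$ with $0\le c_i\le\delta_i+1-n_i$ and $D(\delta_i,n_i)=c_i(\delta_i+1-2c_i)$. Then $c_i\le g$ by (\ref{eq:conn}), and
\begin{equation}\label{eq:e}
e_i\le(c_i-2)\delta_i-2c_i^2+1,\quad\text{with equality exactly when }n_i=\delta_i+1-c_i.
\end{equation}

Suppose first that all $c_i\le1$. Then (\ref{eq:e}) gives $e_i\le-\delta_i$. By (\ref{eq:conn}),
\begin{equation}\label{eq:small}
\sum e_i\le-\sum\delta_i\le1-s.
\end{equation}
Otherwise we may assume that $c:=c_1\ge2$ is the largest of the $c_i$. For $i\ne1$ we have $e_i<(c-2)\delta_i$. This follows from (\ref{eq:e}) if $c_i\ge1$, and from $e_i\le-\delta_i$ if $c_i=0$. Hence
\begin{equation}\label{eq:big}
\sum e_i\le(c-2)\sum\delta_i-2c^2+1\le(c-2)\delta-2c^2+1.
\end{equation}

Both bounds are attained. A tree of $s$ smooth curves joined by $s-1$ nodes has $\sum e_i=1-s$. For $2\le c\le g$, take $s$ rational components and a single singular point with $\delta_1=\delta$ and $n_1=\delta+1-c\ge s$. Then $e_1\ge(c-2)\delta-2c^2+1$. By (\ref{eq:dimN}) and Lemma \ref{lem:pinch}, this proves the formula for $\dim\cU_{g,s}$.

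Now let $s=1$, so that $\delta=g$. The right side of (\ref{eq:big}) is $c(g-2c)-2g+1$. By (\ref{eq:max}) its maximum over all integers $c$ is
\[
e(g):=\lfloor g^2/8\rfloor-2g+1.
\]
For $1\le g\le15$ we have $e(g)<0$. So for $g\le15$ every type with a singular point has $\sum e_i<0$, by (\ref{eq:small}) and (\ref{eq:big}). This proves the assertions for $g\le15$.

For $g\ge16$ we have $e(g)>0$. The maximum is attained exactly when $|4c-g|\le2$, and such $c$ satisfy $4\le c\le g$. Hence $\dim\cU_{g,1}=3g-3+e(g)=\lfloor g^2/8\rfloor+g-2$. A type with $\sum e_i=e(g)$ must have equality throughout (\ref{eq:big}) for one of these $c$. So it has a single singular point, with $\delta_1=g$ and $n_1=g+1-c$, and its normalization is rational.

Since $4c\le g+2$, Proposition \ref{prop:unique} applies to $\Ter(g,g+1-c)$. Thus $\cN_\tau$ has a unique component of maximal dimension, a Grassmann bundle over $\cM_\tau$. The closure of its image is a component of $\cU_{g,1}$ of maximal dimension, with general member as stated. Every component of maximal dimension arises in this way by Lemma \ref{lem:pinch}. Different values of $c$ give different components, because the general members have different numbers of branches. \qed

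\section{Examples}\label{sec:ex}

\begin{example} Both cases of Theorem \ref{thm:ewt} are sharp. For $0\le c<m$, the semigroup $\{0\}\cup[m,2m-c-1]\cup[2m,\infty)$ has effective weight $c(m-c)$. The semigroup generated by $3$ and $7$ has large gaps $4,5,8,11$, with $w=1,1,2,2$. Its effective weight is $6=mc/2$. Equality $\ewt(S)=mc/2$ also holds for every semigroup of multiplicity $2$.
\end{example}

\begin{example} In genus $16$ the largest component of $\cU_{16,1}$ has dimension $46$, against $45$ for smooth curves. Its general member is a rational curve whose singularity consists of $13$ general lines in $\A^9$. In genus $18$ there are two largest components, both of dimension $56$. They come from $15$ lines in $\A^{11}$ and from $14$ lines in $\A^9$.
\end{example}

\begin{example} In low genus Theorem \ref{thm:curves} gives
\[
\dim\cU_{2,s}=\max(4-s,\,-4),\qquad\dim\cU_{3,s}=\max(7-s,\,s-9).
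\]
For fixed $g\ge2$ and large $s$ the maximum is attained at $c=g$, and $\dim\cU_{g,s}=(g-2)s-g^2$.
\end{example}

\begin{example} Let $d\ge2g+1$ and $r=d-g$. Let $H$ be the open subscheme of the Hilbert scheme of $\mathbb{P}^r$ that parametrizes non-degenerate integral curves of degree $d$ and genus $g$. On an integral curve of genus $g$, every line bundle of degree $d$ has $h^1=0$ and $h^0=r+1$, and is very ample \cite{CFHR99}. So a point of $H$ is the same as an integral curve with a line bundle of degree $d$ and a basis of its sections. Hence $H\to\cU_{g,1}$ is smooth and surjective, of relative dimension $g-1+(r+1)^2$. We conclude that
\[
\dim H=r^2+2r+\max\big(4g-3,\ \lfloor g^2/8\rfloor+2g-2\big)\qquad(g\ge1).
\]
\end{example}

\begin{remark} Lemma \ref{lem:cell} ignores the relations among the generators. This loses nothing for the largest families, but in general it gives only an upper bound for an individual stratum. In particular we do not determine the dimension of the Gorenstein locus, nor the components of smaller dimension.
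\end{remark}

\end{document}
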